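\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\complex}{{\mathbb C}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\torus}{{\mathbb T}}
\newcommand{\integers}{{\mathbb Z}}
\newcommand{\cala}{{\mathcal A}}
\newcommand{\calg}{{\mathcal G}}
\newcommand{\calh}{{\mathcal H}}
\newcommand{\call}{{\mathcal L}}
\newcommand{\calm}{{\mathcal M}}
\newcommand{\caln}{{\mathcal N}}
\newcommand{\calq}{{\mathcal Q}}
\newcommand{\calu}{{\mathcal U}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Trace}{\operatorname{Trace}}

\title{Matrix Quantization of Symplectic \'Etale Groupoids\\
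and the Connes Embedding Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We quantize symplectic \'etale groupoids by matrices, with $\hbar$ a
real number and without an invariant connection. It follows that the
von Neumann algebra of a transversely symplectic foliation with almost
everywhere trivial holonomy, twisted by its metaplectic class, is
Connes embeddable. It also follows that the group of $C^1$
symplectomorphisms of a closed symplectic manifold is hyperlinear and
MF, provided that the first Chern class is even on homology classes of
area zero. This includes the area preserving diffeomorphism groups of
all closed oriented surfaces.
\end{abstract}

\section{Introduction}
Noncommutative Poisson algebras were introduced by Block and Getzler
\cite{bg} and Xu \cite{xu}, with the algebras of foliations and of group
actions as the main examples. Tang \cite{tang} constructed formal
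deformation quantizations for groupoids with an invariant symplectic or
Poisson structure, and gave conditions under which integration over the
unit space remains a trace. His construction needs an invariant
connection or properness, and it gives $\hbar$ a numerical value only
when the Poisson structure comes from an action of $\reals^d$.

For a prequantizable closed K\"ahler manifold much more is available.
Toeplitz quantization \cite{bms} turns functions into matrices and the
integral into the trace. Our aim is to do this for a groupoid. We use
the following definition, which for $C^*$-algebras is the notion of an
MF trace \cite{rs}.

\begin{dfn}\label{dfn:model}
Let $A$ be a $*$-algebra with a trace $Tr$. A {\bf matrix model} of
$(A,Tr)$ is a family of linear maps $Q_j:A\to M_{N_j}(\complex)$ such
that, for all $a,a'\in A$,
\begin{enumerate}
\item $\sup_j\|Q_j(a)\|<\infty$;
\item $\|Q_j(a)Q_j(a')-Q_j(aa')\|\to0$ and $\|Q_j(a)^*-Q_j(a^*)\|\to0$;
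\item $\tr Q_j(a)\to Tr(a)/V$, where $V>0$ is a constant.
\end{enumerate}
The norm is the operator norm, $\tr$ is the normalized trace, and
limits are taken along a sequence or an ultrafilter.
\end{dfn}

The existence of matrix models is tied to the following approximation
properties.

\begin{dfn}
A von Neumann algebra with separable predual and a faithful normal
semifinite trace is {\bf Connes embeddable} if each of its corners of
finite trace embeds in an ultrapower of the hyperfinite II$_1$ factor,
preserving the normalized trace. A countable group is {\bf hyperlinear}
if its von Neumann algebra is Connes embeddable. It is {\bf MF} if it
embeds in the unitary group of some
$\prod_jM_{N_j}(\complex)/\bigoplus_jM_{N_j}(\complex)$. An arbitrary
group is hyperlinear (MF) if all its countable subgroups are.
\end{dfn}

Connes' embedding problem \cite{connes} has a negative answer in
general \cite{mip}. Manzoor \cite{manzoor} found a counterexample
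among measured equivalence relations, and Alekseev, Liu and Thom
\cite{alt} found one among groups. So an invariant measure alone does
not give a groupoid a matrix model. We show that an invariant
symplectic form does, up to one explicit twist of order two.

In Section 2, we describe this twist, which comes from the metaplectic
group. In Section 3, we construct the quantization map and compute its
trace. The outcome is Theorem \ref{thm:connes}: {\em the twisted von
Neumann algebra of every essentially free symplectic \'etale groupoid
is Connes embeddable}. The twist is trivial when there is an invariant
metaplectic structure.

In Section 4, we turn to transformation groupoids. There we need no
freeness assumption, and we remove the twist under a condition which
involves only the manifold.

\begin{dfn}\label{dfn:even}
A closed connected symplectic manifold $(M,\omega)$ is {\bf even} if
$c_1(A)$ is even for every $A\in H_2(M;\integers)$ with $\omega(A)=0$.
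\end{dfn}

Spin manifolds are even, for instance surfaces, tori and K3 surfaces.
So are manifolds with $c_1\in\reals[\omega]$, such as $\complex P^n$.
On any $M$, the condition holds when $[\omega]$ lies outside a
countable union of hyperplanes. Theorem \ref{thm:group} states that
{\em for an even $M$ and any countable group $\Gamma$ of $C^1$
symplectomorphisms, the algebra of $M\rtimes\Gamma$ has a matrix model.
In particular $L^\infty(M)\rtimes\Gamma$ is Connes embeddable, and the
whole symplectomorphism group of $M$ is hyperlinear and MF.}

The closest earlier work is that of Charles and Polterovich \cite{cp}.
For an even manifold with rational symplectic class, they constructed
an asymptotic projective representation of the group of smooth
Hamiltonian diffeomorphisms, and used it to obstruct Hamiltonian
actions. The MF property in that case can be read off from their
results. They solve the Schr\"odinger equation along a Hamiltonian
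isotopy. We work with germs instead, which allows us to treat
holonomy, maps not isotopic to the identity, irrational symplectic
classes and $C^1$ regularity. Single symplectic maps were quantized
earlier by Zelditch \cite{zel}. Our formula for the quantization map is
a wave packet formula of the kind used by C\'ordoba and Fefferman
\cite{cf} and Littlejohn \cite{lit}. Gluing operators over Darboux
charts, and the resulting condition on $[\omega]/2\pi\hbar+c_1/2$, go
back to Karasev and Maslov \cite{km} and Fedosov \cite{fe}.

\begin{rmk}
We control products only to leading order in $\hbar$, so we do not
construct a star product. We do not know whether the evenness
assumption can be dropped. We also prove nothing for general Poisson
groupoids. The zero Poisson structure would include volume preserving
diffeomorphisms in all dimensions, and our method does not reach these.
\end{rmk}

\section{The Metaplectic Extension}
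In this section, we attach to a symplectic \'etale groupoid a central
extension by $\reals\times\{\pm1\}$, and describe the algebras that it
defines.

\subsection{Symplectic \'etale groupoid}
Let $E=\reals^{2n}$ with $\omega=\sum dp_i\wedge dq_i$, and let
$\alpha$ be the primitive $\alpha_z(v)=\frac12\omega(z,v)$. We write
$Mp\to Sp(E)$, $m\mapsto\bar m$, for the connected double cover. Its
kernel is $\{\pm1\}$.

\begin{dfn}
A {\bf symplectic \'etale groupoid} is a second countable \'etale
groupoid $\calg$, not necessarily Hausdorff, with the following
properties. Its unit space $X$ is an open subset of $E$, and for every
local bisection $b:U\to\calg$ the map $g=t\circ b$ is a $C^1$
symplectomorphism of $U$ onto an open subset of $X$. Here $s$ and $t$
are the source and target maps, and $s\circ b=id$. We call $\calg$
{\bf essentially free} if almost every point of $X$ has trivial
isotropy group.
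\end{dfn}

For $\gamma=b(x)$ we put $d\gamma=dg_x\in Sp(E)$. The requirement
$X\subset E$ is harmless. If the unit space is any symplectic manifold,
cover it by countably many bounded Darboux charts, translate the charts
until they are disjoint in $E$, and pull the groupoid back to their
union. This changes the von Neumann algebra only by a stable
isomorphism.

\begin{ex}\label{ex:groupoids}
\begin{enumerate}
\item Foliation. The holonomy groupoid of a transversely symplectic
foliation, reduced to a complete transversal made of Darboux charts, is
a symplectic \'etale groupoid. It is essentially free when almost every
leaf has trivial holonomy. This is automatic for real analytic
foliations.
\item Transformation groupoid. Let a countable group $\Gamma$ act on
$(M,\omega)$ by $C^1$ symplectomorphisms, and let $\kappa:X\to M$ be a
cover by disjoint Darboux charts. The pullback of $M\rtimes\Gamma$ is
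the Hausdorff groupoid
\[
\calg=\{(y,g,x)\in X\times\Gamma\times X:\ \kappa(y)=g\kappa(x)\}.
\]
\end{enumerate}
\end{ex}

\begin{dfn}
The {\bf metaplectic extension} of $\calg$ is the groupoid
\[
\hat\calg=\{(\gamma,\sigma,m)\in\calg\times\reals\times Mp:\
\bar m=d\gamma\},
\]
with product $(\gamma,\sigma,m)(\gamma',\sigma',m')
=(\gamma\gamma',\sigma+\sigma',mm')$. A {\bf lifted bisection} is a map
$\hat b=(b,S,m):U\to\hat\calg$ such that $b$ is a local bisection, $m$
is continuous, $S$ is $C^1$, and
\begin{equation}\label{eq:action}
dS=g^*\alpha-\alpha,\qquad g=t\circ b.
\end{equation}
\end{dfn}

Stokes' formula holds for $C^1$ maps, by smooth approximation. Hence
the continuous form $g^*\alpha-\alpha$ has integral zero around every
triangle in $U$, and it has local $C^1$ primitives. So every bisection
with simply connected domain can be lifted. Two lifts over a connected
domain differ by a constant central element
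$(\sigma,\epsilon)\in\reals\times\{\pm1\}$. By the chain rule, products
and inverses of lifted bisections are lifted bisections.

\subsection{Groupoid algebra}
For a lifted bisection $\hat b$ with domain $U$ and $f\in C_c(U)$, let
$[f,\hat b]$ be the function on $\hat\calg$ which equals $f(x)$ at
$\hat b(x)$ and vanishes off the image of $\hat b$. Let $\cala$ be the
linear span of these functions. It is a $*$-algebra under convolution,
with
\[
[f_1,\hat b_1]\diamond[f_2,\hat b_2]
=[(f_1\circ g_2)f_2,\ \hat b_1\hat b_2],\qquad
[f,\hat b]^*=[\bar f\circ g^{-1},\ \hat b^{-1}].
\]
The unit bisection, with $S=0$ and $m=1$, embeds $C_c(X)$ in $\cala$.
For an open set $Y\subset X$, we write $\cala_Y\subset\cala$ for the
algebra of the reduced groupoid $\calg|_Y$.

Let $\chi:\reals\to\torus$ be a group homomorphism, {\em not assumed
continuous}. Let $\call_\chi$ be the line bundle on $\calg$ associated
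to $\hat\calg$ by the character
$(\sigma,\epsilon)\mapsto\epsilon\chi(\sigma)$. Thus each $\hat\gamma$
over $\gamma$ gives a unit vector $\langle\hat\gamma\rangle$ in the
fiber at $\gamma$, and
\[
\langle(\sigma,\epsilon)\hat\gamma\rangle
=\epsilon\chi(\sigma)\langle\hat\gamma\rangle,\qquad
\langle\hat\gamma\rangle\langle\hat\gamma'\rangle
=\langle\hat\gamma\hat\gamma'\rangle .
\]
The sections $\langle\hat b\rangle$ have locally constant transition
functions, and we use them to make $\call_\chi$ a flat bundle. The
formula
\[
\pi_\chi(a)(\gamma)=\sum_{\hat\gamma\ \mathrm{over}\ \gamma}
a(\hat\gamma)\langle\hat\gamma\rangle
\]
defines a $*$-homomorphism of $\cala$ onto the twisted groupoid algebra
$C_c(\calg,\chi)$. The latter is spanned by the continuous sections of
$\call_\chi$ with compact support in a bisection.

Over the units, $\call_\chi$ is canonically trivial. Since bisections
preserve Lebesgue measure,
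\[
Tr_\omega(a)=\int_X a(1_x)\,dx
\]
is a trace on $C_c(\calg,\chi)$. It extends to a faithful normal
semifinite trace on the von Neumann algebra $\caln(\calg,\chi)$ of the
regular representation.

\begin{dfn}
We call $\calg$ {\bf metaplectic} if $\gamma\mapsto d\gamma$ lifts to a
continuous homomorphism $m:\calg\to Mp$.
\end{dfn}

In this case $\gamma\mapsto\langle(\gamma,0,m(\gamma))\rangle$ is a
flat multiplicative section of $\call_1$. So $\caln(\calg,1)$ is the
ordinary von Neumann algebra of $\calg$.

\section{Quantization of a Symplectic \'Etale Groupoid}
In 3.1, we represent $\cala$ asymptotically on $L^2(\reals^n)$. In 3.2,
we cut the operators down to matrices and compute their traces. In 3.3,
we deduce the embedding theorem.

\subsection{Quantization}
Let $\calh=L^2(\reals^n)$, with inner product linear in the second
variable, and let $\varphi$ be the standard Gaussian unit vector. We
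recall three facts about the Weyl operators $W(z)$, $z\in E$, and the
metaplectic representation \cite[Chapters 1 and 4]{folland}.
\begin{enumerate}
\item Both are unitary and strongly continuous, $-1\in Mp$ acts as
$-1$, and
\[
W(z)W(z')=e^{i\omega(z,z')/2}W(z+z'),\qquad mW(z)m^{-1}=W(\bar mz).
\]
\item We have $|\langle\varphi,W(z)\varphi\rangle|=e^{-|z|^2/4}$, and
$(2\pi)^{-n}\int\langle W(z)\varphi,\psi\rangle W(z)\varphi\,dz=\psi$
weakly for all $\psi\in\calh$.
\item The function $|\langle W(z)\varphi,m\varphi\rangle|^2$ is a
centered Gaussian in $z$ with covariance $(1+\bar m\bar m^T)/2$. So for
$m$ in a compact set there is $c>0$ with
$|\langle W(z)\varphi,m\varphi\rangle|\le e^{-c|z|^2}$.
\end{enumerate}
For $0<\hbar\le1$ we put
\[
W_\hbar(x)=W(x/\sqrt\hbar),\qquad\varphi_x=W_\hbar(x)\varphi,\qquad
d_\hbar x=(2\pi\hbar)^{-n}dx .
\]
If $P_x$ is the projection onto $\varphi_x$, then
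$\int_EP_x\,d_\hbar x=1$. The formula
\[
R_\hbar(\gamma,\sigma,m)=e^{i\sigma/\hbar}\,W_\hbar(t(\gamma))\,m\,
W_\hbar(s(\gamma))^{-1}
\]
defines a homomorphism from $\hat\calg$ to the unitary group of
$\calh$. It quantizes the affine map tangent to $\gamma$. We define the
{\bf quantization map} on $\cala$ by
\begin{equation}\label{eq:Q}
Q_\hbar(a)=\int_X\ \sum_{s(\hat\gamma)=x}a(\hat\gamma)\,
R_\hbar(\hat\gamma)P_x\ d_\hbar x .
\end{equation}
The integral converges in trace norm. On $C_c^\infty(X)$ this is
Berezin's quantization, whose commutators are given to first order by
the Poisson bracket \cite{coburn}.

\begin{thm}\label{thm:quant}
For $a,a'\in\cala$ we have $\sup_\hbar\|Q_\hbar(a)\|<\infty$, and as
$\hbar\to0$,
\[
\|Q_\hbar(a)Q_\hbar(a')-Q_\hbar(a\diamond a')\|\to0,\qquad
\|Q_\hbar(a)^*-Q_\hbar(a^*)\|\to0 .
\]
\end{thm}

It is enough to consider elements $a=[f,\hat b]$. For such an element
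we write $R(x)=R_\hbar(\hat b(x))$ and $T(x)=f(x)R(x)$, and we extend
$T$ by zero to $E$. Then $Q_\hbar(a)=\int T(x)P_x\,d_\hbar x$. The proof
rests on the following lemma, which is where (\ref{eq:action}) is used.

\begin{lem}\label{lem:local}
For every $r>0$,
\[
\delta_\hbar(r)\stackrel{def}{=}\sup_{|y-x|\le r\sqrt\hbar}
\|(T(y)-T(x))\varphi_x\|\longrightarrow0,\qquad\hbar\to0 .
\]
\end{lem}
\pf We may assume that $x$ or $y$ lies in $\supp f$. For small $\hbar$
the segment $[x,y]$ then lies in a fixed compact subset of $U$, and all
the estimates below are uniform. As $f$ is uniformly continuous, it
suffices to show that $R(x)^{-1}R(y)\varphi_x-\varphi_x\to0$.

Put $v=(y-x)/\sqrt\hbar$ and $w=(gy-gx)/\sqrt\hbar$. The Weyl relations
give
\begin{equation}\label{eq:compare}
R(x)^{-1}R(y)\varphi_x
=e^{i\Phi/\hbar}\,W_\hbar(x)\,m(x)^{-1}W(w)\,m(y)W(-v)\varphi,
\end{equation}
where
\[
\Phi=S(y)-S(x)-\tfrac12\omega(gx,gy)+\tfrac12\omega(x,y).
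\]
Let $\eta(u)=g(x+u(y-x))$ for $0\le u\le1$. The integral of $\alpha$
over $[x,y]$ is $\frac12\omega(x,y)$, so (\ref{eq:action}) gives
\[
\Phi=\int_\eta\alpha-\tfrac12\omega(gx,gy)
=\frac12\int_0^1\omega\bigl(\eta(u)-\eta(0),\eta'(u)\bigr)\,du .
\]
Since $g$ is $C^1$, we have $\eta'(u)=dg_x(y-x)+o(\sqrt\hbar)$ and
$\eta(u)-\eta(0)=u\,dg_x(y-x)+o(\sqrt\hbar)$. The leading terms are
parallel and of size $O(\sqrt\hbar)$. Therefore $\Phi=o(\hbar)$.

Moreover $w-dg_xv\to0$, and $m$ is uniformly continuous on compact
sets. The map
\[
(m,w,m',v)\longmapsto m^{-1}W(w)\,m'W(-v)\varphi
\]
is uniformly continuous on compact sets, and its value is $\varphi$
when $m'=m$ and $w=\bar mv$. So the right side of (\ref{eq:compare}) is
$\varphi_x+o(1)$. $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm:quant}.}

{\bf Step 1.} We pass to integral kernels. The map
$(B\psi)(z)=\langle\varphi_z,\psi\rangle$ is an isometry from $\calh$
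into $L^2(E,d_\hbar z)$. We have $BQ_\hbar(a)=KB$, and hence
$Q_\hbar(a)=B^*KB$, where $K$ has the kernel
\begin{equation}\label{eq:kernel}
K(z,x)=\langle\varphi_z,T(x)\varphi_x\rangle,\qquad
|K(z,x)|\le|f(x)|\,e^{-c|z-gx|^2/\hbar}.
\end{equation}
The Schur norm
\[
\|K\|_S=\max\Bigl(\sup_x\int|K(z,x)|\,d_\hbar z,\
\sup_z\int|K(z,x)|\,d_\hbar x\Bigr)
\]
is submultiplicative and dominates the operator norm. Since $g$ is
injective and preserves volume, (\ref{eq:kernel}) bounds $\|K\|_S$
independently of $\hbar$. This proves the first assertion.

Call a family of kernels $K_\hbar$ {\em tight} if for every
$\varepsilon>0$ there are measurable sets
$\Delta_\hbar\subset E\times E$ with
\[
\limsup_{\hbar\to0}\|1_{\Delta_\hbar}\|_S<\infty,\qquad
\limsup_{\hbar\to0}\|(1-1_{\Delta_\hbar})\cdot K_\hbar\|_S\le\varepsilon,
\]
the product being pointwise. Linear combinations and adjoints of tight
families are tight. A tight family which tends to zero uniformly on
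$E\times E$ tends to zero in the Schur norm.

For a compact set $C\subset U$, the indicator function of
\begin{equation}\label{eq:tube}
\{(z,x):\ x\in C,\ |z-gx|\le r\sqrt\hbar\}
\end{equation}
has Schur norm at most a constant times $r^{2n}$. Let $K^r$ be the
restriction of $K$ to this set, with $C=\supp f$. By (\ref{eq:kernel}),
$\|K-K^r\|_S\to0$ as $r\to\infty$, uniformly in $\hbar$. So $K$ is
tight.

{\bf Step 2.} We consider products. Let $a_i=[f_i,\hat b_i]$ for
$i=1,2$, and let $a_3=a_1\diamond a_2$. Since
$BQ_\hbar(a_1)Q_\hbar(a_2)=K_1K_2B$, it suffices to show that
$K_1K_2-K_3$ is tight and tends to zero uniformly.

Let $C_1$ be a compact neighborhood of $\supp f_1$ in the domain of
$g_1$, and let $\ell$ be a Lipschitz constant of $g_1$ on $C_1$. If
$(K_1^rK_2^r)(z,x)\neq0$, then $x\in\supp f_2$, and some
$y\in\supp f_1$ satisfies $|y-g_2x|\le r\sqrt\hbar$ and
$|z-g_1y|\le r\sqrt\hbar$. For small $\hbar$ it follows that
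$g_2x\in C_1$ and $|z-g_1g_2x|\le(1+\ell)r\sqrt\hbar$. Thus
$K_1^rK_2^r$ is supported in a set of the form (\ref{eq:tube}) for the
map $g_1g_2$. Also $\|K_1K_2-K_1^rK_2^r\|_S\to0$ as $r\to\infty$,
uniformly in $\hbar$. So $K_1K_2$ is tight, and so is $K_1K_2-K_3$.

Both kernels vanish unless $x\in\supp f_2$. For such $x$ we have
$T_3(x)=T_1(g_2x)T_2(x)$ and
$T_2(x)\varphi_x=\int K_2(y,x)\varphi_y\,d_\hbar y$. Therefore
\[
(K_1K_2-K_3)(z,x)=\int\bigl\langle\varphi_z,
(T_1(y)-T_1(g_2x))\varphi_y\bigr\rangle\,K_2(y,x)\,d_\hbar y .
\]
With $\delta_\hbar$ as in Lemma \ref{lem:local} for $a_1$, the absolute
value is at most
\[
\delta_\hbar(r)\|K_2\|_S+2\|f_1\|_\infty\|K_2-K_2^r\|_S .
\]
Letting $\hbar\to0$ and then $r\to\infty$ proves the uniform
convergence.

{\bf Step 3.} We consider adjoints. Let $K'$ be the adjoint of the
kernel of $a^*$, so that $Q_\hbar(a^*)^*=B^*K'B$. Then
\[
K'(z,x)=\langle\varphi_z,T(g^{-1}z)\varphi_x\rangle
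\]
for $z\in g(U)$, and $K'(z,x)=0$ otherwise. The family $K-K'$ is tight
by Step 1. If $z\in g(U)$ and $|g^{-1}z-x|\le r\sqrt\hbar$, then
$|(K-K')(z,x)|\le\delta_\hbar(r)$.

Let $(z,x)$ be any other pair. Then
$|K'(z,x)|\le\|f\|_\infty e^{-cr^2}$, by (\ref{eq:kernel}) applied to
$a^*$, after decreasing $c$ if necessary. Let $\ell$ be a Lipschitz
constant of $g^{-1}$ on a compact neighborhood of $g(\supp f)$ in
$g(U)$. If $x\in\supp f$ and $\hbar$ is small, then
$|z-gx|>r\sqrt\hbar/\ell$, since otherwise we would be in the first
case. Hence $|K(z,x)|\le\|f\|_\infty e^{-cr^2/\ell^2}$. As $r$ is
arbitrary, $K-K'$ tends to zero uniformly, and therefore in norm.
$\Box$

\subsection{A trace formula}
The central element $(\sigma,\epsilon)$ acts in (\ref{eq:Q}) by the
scalar $\epsilon e^{i\sigma/\hbar}$, which has no limit as
$\hbar\to0$ unless $\sigma=0$. The next lemma takes the place of the
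usual integrality condition on $\omega$.

\begin{lem}\label{lem:kronecker}
For every homomorphism $\chi:\reals\to\torus$ there is an ultrafilter
$\calu$ on $(0,1]$, converging to $0$, such that
$\lim_\calu e^{i\sigma/\hbar}=\chi(\sigma)$ for all $\sigma\in\reals$.
\end{lem}
\pf Fix $\sigma_1,\dots,\sigma_k$ and $\varepsilon>0$. By Kronecker's
theorem, the closure of
$\{(e^{i\sigma_j/\hbar})_j:\ 0<\hbar<\varepsilon\}$ is the subgroup of
$\torus^k$ cut out by the integer relations among the $\sigma_j$. This
subgroup contains $(\chi(\sigma_j))_j$. So the sets
$\{\hbar<\varepsilon:\ |e^{i\sigma/\hbar}-\chi(\sigma)|<\varepsilon\}$
have the finite intersection property. $\Box$

\medskip
Given integers $N_\hbar$, let $\calm$ be the norm ultraproduct of the
algebras $M_{N_\hbar}(\complex)$. It consists of the bounded families,
modulo those whose norm tends to zero along $\calu$. It carries the
tracial state $\tau=\lim_\calu\tr$. For a bisection $b$ we put
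\[
I(b)=\{x:\ gx=x\ \text{and}\ b(x)\ \text{is not a unit}\}.
\]

\begin{thm}\label{thm:trace}
Let $\chi$ and $\calu$ be as in Lemma \ref{lem:kronecker}, and let $Y$
be a nonempty relatively compact open subset of $X$. There are $V>0$
and projections $F_\hbar$ on $\calh$, of rank
$N_\hbar=\lceil V(2\pi\hbar)^{-n}\rceil$, with the following
properties.
\begin{enumerate}
\item The map $\calq(a)=(F_\hbar Q_\hbar(a)F_\hbar)_\hbar$ is a
$*$-homomorphism $\cala_Y\to\calm$.
\item For $a=[f,\hat b]\in\cala_Y$,
\begin{equation}\label{eq:trace}
\bigl|V\tau(\calq(a))-Tr_\omega(\pi_\chi(a))\bigr|\le\int_{I(b)}|f|\,dx .
\end{equation}
\item If $\calg$ is Hausdorff, $\calq$ factors through
$C_c(\calg|_Y,\chi)$.
\end{enumerate}
In particular, if $\calg$ is Hausdorff and essentially free, then
$(C_c(\calg|_Y,\chi),Tr_\omega)$ has a matrix model.
\end{thm}
\pf 1. Choose $f_0\in C_c(X)$ with $0\le f_0\le1$ and $f_0=1$ near
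$\overline Y$. Put $V=2\int f_0\,dx$ and $A_\hbar=Q_\hbar(f_0)$. Then
$0\le A_\hbar\le1$ and $\Trace A_\hbar=\frac12V(2\pi\hbar)^{-n}$. So the
spectral projection of $A_\hbar$ for $[\frac12,1]$ has rank at most
$N_\hbar$. Let $F_\hbar$ be a projection of rank $N_\hbar$ which
dominates it. Then
\begin{equation}\label{eq:cut}
1-F_\hbar\le4(1-A_\hbar)^2,\qquad1-F_\hbar\le2(1-A_\hbar).
\end{equation}
For $a\in\cala_Y$ we have $f_0\diamond a=a=a\diamond f_0$. By Theorem
\ref{thm:quant} and the first inequality in (\ref{eq:cut}), both
$(1-F_\hbar)Q_\hbar(a)$ and $Q_\hbar(a)(1-F_\hbar)$ tend to zero in
norm. The first assertion now follows from Theorem \ref{thm:quant}.

2. By the second inequality in (\ref{eq:cut}),
\[
\|(1-F_\hbar)\varphi_x\|^2\le
2\int_E(1-f_0(z))\,e^{-|z-x|^2/2\hbar}\,d_\hbar z\longrightarrow0
\]
uniformly for $x\in Y$. So the trace norm of
$(2\pi\hbar)^nQ_\hbar(a)(1-F_\hbar)$ tends to zero, and
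\[
V\tau(\calq(a))=\lim_\calu\,(2\pi\hbar)^n\Trace Q_\hbar(a)
=\lim_\calu\int_UK(x,x)\,dx .
\]
We divide $U$ into three parts. The integral over $\{x:gx\neq x\}$
tends to zero as $\hbar\to0$, by (\ref{eq:kernel}) and dominated
convergence. The integral over $I(b)$ is bounded by the right side of
(\ref{eq:trace}). What remains is the open set $U_0$ on which $b$ is
the unit bisection. There $S$ and $m=\pm1$ are locally constant, and
$K(x,x)=f(x)m(x)e^{iS(x)/\hbar}$. The integral over $U_0$ is a sum over
the countably many components of $U_0$, and this sum converges
uniformly in $\hbar$. Its limit along $\calu$ is therefore
\[
\int_{U_0}f\,m\,\chi(S)\,dx=Tr_\omega(\pi_\chi(a)).
\]

3. Let $a=\sum_j[f_j,\hat b_j]$ and suppose that $\pi_\chi(a)=0$. The
compact sets $b_j(\supp f_j)$ are closed, because $\calg$ is Hausdorff.
So every arrow has a connected bisection as a neighborhood which, for
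each $j$, either lies in the image of $b_j$ or misses
$b_j(\supp f_j)$. Pointwise multiplication by a function on $\calg$
commutes with $\pi_\chi$. Using a partition of unity, we may therefore
assume that all $b_j$ are equal and have connected domain. Then
$\hat b_j=(\sigma_j,\epsilon_j)\hat b_1$ with constants
$\sigma_j,\epsilon_j$, and the equation $\pi_\chi(a)=0$ says that
$\sum_j\epsilon_j\chi(\sigma_j)f_j=0$. Hence
\[
Q_\hbar(a)=\sum_j\epsilon_j\bigl(e^{i\sigma_j/\hbar}-\chi(\sigma_j)\bigr)
\,Q_\hbar([f_j,\hat b_1]),
\]
which tends to zero in norm along $\calu$.

If $\calg$ is also essentially free, every $I(b)$ is a null set. Any
linear lift of the map $C_c(\calg|_Y,\chi)\to\calm$ is then a matrix
model. $\Box$

\subsection{Connes embedding}
The next theorem does not require $\calg$ to be Hausdorff.

\begin{thm}\label{thm:connes}
Let $\calg$ be an essentially free symplectic \'etale groupoid. Then
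$\caln(\calg,\chi)$ is Connes embeddable for every $\chi$. If $\calg$ is
metaplectic, its ordinary von Neumann algebra is Connes embeddable.
\end{thm}
\pf Write $\caln=\caln(\calg,\chi)$, and let $Y$ be as in Theorem
\ref{thm:trace}. The algebra $\pi_\chi(\cala_Y)$ is weakly dense in
$1_Y\caln1_Y$, because elements of $C_c(Y)$ approximate $1_Y$ strongly.
Compose $\calq$ with the quotient map from $\calm$ to the tracial
ultraproduct of the matrix algebras. By (\ref{eq:trace}) and essential
freeness,
\[
V\,\tau\circ\calq=Tr_\omega\circ\pi_\chi\quad\text{on }\cala_Y .
\]
Both traces are faithful and normal on the respective von Neumann
algebras. By uniqueness of the GNS construction, the weak closure of
the image of $\calq$ is isomorphic to $1_Y\caln1_Y$, with proportional
traces. So $1_Y\caln1_Y$ embeds in a corner of a tracial ultraproduct
of matrix algebras, and it is Connes embeddable.

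Now let $P\in\caln$ be any projection of finite trace, and let $P_Y$ be
the support of $P1_YP$. Then $P_Y$ is equivalent to a subprojection of
$1_Y$, so $P_Y\caln P_Y$ is Connes embeddable. As $Y$ increases to $X$,
$P_Y$ increases to $P$. Connes embeddability passes to increasing
unions, so it holds for $P\caln P$. The last assertion is the case
$\chi=1$. $\Box$

\medskip
By Example \ref{ex:groupoids}, the theorem applies to every real
analytic transversely symplectic foliation. It also applies to some
foliations which have no invariant transverse measure.

\begin{ex}
Codimension one. Let an essentially free \'etale groupoid act on an open
set $J\subset\reals$ by increasing $C^2$ diffeomorphisms. It then acts
on $J\times(0,\infty)$ by
$g(q,p)=(\gamma(q),\,p/\gamma'(q))$. This is the Maharam extension,
whose von Neumann algebra is the continuous core of the original one.
The maps $g$ preserve $p\,dq=\alpha-d\beta$, where $\beta=-pq/2$, so we
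may take $S=\beta\circ g-\beta$. Their derivatives lie in the group of
lower triangular matrices with positive diagonal, which is simply
connected and lifts to $Mp$. So the extension is metaplectic, and the
continuous core is Connes embeddable. This covers all transversely
oriented real analytic foliations of codimension one.
\end{ex}

\section{Transformation Groupoids}
In this section, $(M,\omega)$ is a closed connected symplectic manifold
with its Liouville measure. In 4.1, we construct matrix models for the
untwisted algebra of $M\rtimes\Gamma$. In 4.2, we give two
consequences.

\subsection{Removing the twist}
The algebra $C_c(M\rtimes\Gamma)$ consists of the finite sums
$a=\sum_gf_g\,g$ with $f_g\in C(M)$, subject to
$gfg^{-1}=f\circ g^{-1}$. Its trace is $Tr_\omega(a)=\int_Mf_1$.

\begin{thm}\label{thm:group}
Let $(M,\omega)$ be even, and let $\Gamma$ be a countable group of $C^1$
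symplectomorphisms of $M$. Then $(C_c(M\rtimes\Gamma),Tr_\omega)$ has a
matrix model $(Q_j)_{j\ge1}$ with $Q_j(1)=1$. Consequently
$L^\infty(M)\rtimes\Gamma$ is Connes embeddable, and the group of all
$C^1$ symplectomorphisms of $M$ is hyperlinear and MF.
\end{thm}
\pf In Steps 1--4 we assume that $\Gamma$ is finitely generated. Choose
a finite good cover $\{U_i\}$ of $M$ by bounded Darboux charts, and let
$\kappa:X\to M$ and $\calg$ be as in Example \ref{ex:groupoids}. Let
$\calg_g$ be the set of arrows of the form $(y,g,x)$. Thus $\calg_1$ is
the \v Cech groupoid of the cover.

{\bf Step 1.} We choose $\chi$ so that the twist is trivial on
$\calg_1$. Let $\mu_\infty$ be the discrete group of all roots of
unity. Since $M$ is even, the character $A\mapsto(-1)^{c_1(A)}$ of
$H_2(M;\integers)$ factors through the group of periods of $\omega$.
Since $\mu_\infty$ is divisible, there is a homomorphism
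$\chi:\reals\to\mu_\infty$ with
\begin{equation}\label{eq:chi}
\chi(\omega(A))=(-1)^{c_1(A)},\qquad A\in H_2(M;\integers).
\end{equation}
Let $\Sigma\subset\call_\chi$ consist of the vectors
$\zeta\langle\hat\gamma\rangle$ with $\zeta\in\mu_\infty$. It is a
central extension of $\calg$ and a principal $\mu_\infty$-bundle over
it.

Lift the changes of chart to $\hat b_{ij}=(b_{ij},S_{ij},m_{ij})$. On
triple intersections we have
$\hat b_{ij}\hat b_{jk}=(\sigma_{ijk},\epsilon_{ijk})\hat b_{ik}$, with
constants $\sigma_{ijk}$ and $\epsilon_{ijk}$. If $\alpha_i$ is the form
$\alpha$ in the $i$-th chart, then $d\alpha_i=\omega$ and
$dS_{ij}=\alpha_i-\alpha_j$. So the \v Cech cocycle $\sigma_{ijk}$
represents $[\omega]$, up to sign. The cocycle $\epsilon_{ijk}$
represents the obstruction to a metaplectic structure on $M$, which is
$c_1$ modulo $2$. By (\ref{eq:chi}), the cocycle
$\epsilon_{ijk}\chi(\sigma_{ijk})$ is trivial in
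\[
H^2(M;\mu_\infty)=\operatorname{Hom}(H_2(M;\integers),\mu_\infty).
\]
Multiplying the sections $\langle\hat b_{ij}\rangle$ by suitable roots
of unity, we obtain a continuous multiplicative section $e$ of $\Sigma$
over $\calg_1$.

{\bf Step 2.} We extend $e$ to a subgroup of finite index. For
$g\in\Gamma$, identify an element $\xi\in\Sigma$ over $(y,g,x)$ with all
the products $e(y',1,y)\,\xi\,e(x,1,x')$. The quotient is a principal
$\mu_\infty$-bundle $L_g$ over $M$, with projection
$\xi\mapsto\kappa(x)$. The product of $\Sigma$ gives isomorphisms
$h^*L_g\otimes L_h\cong L_{gh}$. Hence
\[
\theta\cdot g=g^*\theta+[L_g]
\]
defines a right action of $\Gamma$ on
$H^1(M;\mu_\infty)=\operatorname{Hom}(H_1(M;\integers),\mu_\infty)$.

This is a torsion group, and for each $N$ the subgroup killed by $N$ is
finite. Choose $N$ which kills $[L_g]$ for all $g$ in a finite
symmetric generating set. The action then preserves this finite
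subgroup. So the stabilizer of $0$, namely
\[
\Gamma_0=\{g\in\Gamma:\ L_g\ \text{is trivial}\},
\]
has finite index in $\Gamma$.

For each $g\neq1$ in $\Gamma_0$, choose a continuous section of $L_g$.
It defines a section of $\Sigma$ over $\calg_g$, which we again denote
by $e$. Two continuous sections of $L_{gh}$ differ by a constant,
because $M$ is connected. So there are scalars $\zeta(g,h)$ with
\[
e(z,g,y)\,e(y,h,x)=\zeta(g,h)\,e(z,gh,x),\qquad g,h\in\Gamma_0,
\]
and $\zeta(g,1)=\zeta(1,g)=1$.

{\bf Step 3.} We quantize. Choose $\rho\ge0$ in $C_c(X)$ such that
$\rho^2$ sums to $1$ on every fiber of $\kappa$. Let $Y$ be a
relatively compact neighborhood of $\supp\rho$ in $X$. For
$g\in\Gamma_0$ and $f\in C(M)$, define elements of
$C_c(\calg|_Y,\chi)$, supported in $\calg_g$ and $\calg_1$
respectively, by
\[
u_g(y,g,x)=\rho(y)\rho(x)\,e(y,g,x),\qquad
\phi(f)(y,1,x)=f(\kappa(x))\,u_1(y,1,x).
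\]
Summing $\rho^2$ over the middle variable shows that $\phi$ is a
$*$-homomorphism with $\phi(1)=u_1$, and that
\[
\begin{gathered}
u_g^*\diamond u_g=u_g\diamond u_g^*=u_1,\qquad
u_g\diamond u_h=\zeta(g,h)u_{gh},\\
u_g\diamond\phi(f)=\phi(f\circ g^{-1})\diamond u_g .
\end{gathered}
\]
Since $\calg$ is Hausdorff, we may apply the homomorphism $\calq$ of
Theorem \ref{thm:trace} to these elements. We decompose each of them by
a partition of unity on $\calg$ and add up the inequalities
(\ref{eq:trace}). The groupoid $\calg_1$ has trivial isotropy. For
$g\neq1$ the set $\calg_g$ contains no units, and it contains $(x,g,x)$
exactly when $\kappa(x)$ lies in the fixed point set $M^g$. We obtain
\[
V\tau(\calq(\phi(f)))=\int_Mf,\qquad
V|\tau(\calq(u_g))|\le\vol(M^g)\quad(g\neq1).
\]

The projection $\calq(u_1)$ is represented by a family of projections,
whose ranks are asymptotic to $\vol(M)(2\pi\hbar)^{-n}$. So the corner
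of $\calm$ which it cuts out is again a norm ultraproduct of matrix
algebras. From now on we work in this corner, denote its normalized
trace by $\tau$, and omit $\calq$. The $u_g$ are then unitary, and
\begin{equation}\label{eq:fix}
\tau(\phi(f))=\frac1{\vol(M)}\int_Mf,\qquad
|\tau(u_g)|\le\frac{\vol(M^g)}{\vol(M)}<1\quad(g\neq1).
\end{equation}
The last inequality holds because $M^g$ is a proper closed subset of
$M$.

{\bf Step 4.} We remove the scalars $\zeta$ and the fixed point terms.
For $k\ge1$ put
\[
v_g=(u_g\otimes\bar u_g)^{\otimes k},\qquad
\psi(f)=\phi(f)\otimes1\otimes\cdots\otimes1 ,
\]
where tensor products and complex conjugates are taken on representing
matrices. Then $v$ is a unitary representation of $\Gamma_0$, and
$v_g\psi(f)v_g^*=\psi(f\circ g^{-1})$. Moreover
$\tau(\psi(f))=\tau(\phi(f))$, and
\begin{equation}\label{eq:power}
|\tau(\psi(f)v_g)|\le\|f\|_\infty\,|\tau(u_g)|^{2k-1}.
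\end{equation}

Now we induce to $\Gamma$. Let $h_1,\dots,h_d$ represent
$\Gamma/\Gamma_0$. Send $f$ to the diagonal matrix with entries
$\psi(f\circ h_i)$. Send $g\in\Gamma$ to the matrix whose $(i,j)$ entry
is $v_{h_i^{-1}gh_j}$ if $h_i^{-1}gh_j\in\Gamma_0$, and $0$ otherwise.
This defines a unital $*$-homomorphism $\Psi_k$ from
$C_c(M\rtimes\Gamma)$ to a norm ultraproduct of matrix algebras. It is
contractive for the norm $\|\sum f_g\,g\|_1=\sum\|f_g\|_\infty$. The
$h_i$ preserve volume, so (\ref{eq:fix}) and (\ref{eq:power}) give
\[
\lim_{k\to\infty}\tau(\Psi_k(a))=\frac{Tr_\omega(a)}{\vol(M)},\qquad
a\in C_c(M\rtimes\Gamma).
\]

{\bf Step 5.} Let $\Gamma$ be any countable group of $C^1$
symplectomorphisms. Choose a countable unital $*$-subalgebra
$\{a_1,a_2,\dots\}$ of $C_c(M\rtimes\Gamma)$ over ${\mathbb Q}[i]$ which
is dense for $\|\cdot\|_1$. The elements $a_1,\dots,a_j$ involve only a
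finitely generated subgroup. Apply Step 4 to this subgroup with $k$
large, and then choose $\hbar$ in a suitable member of $\calu$. We
obtain matrices $Q_j(a_1),\dots,Q_j(a_j)$ for which the following hold
up to an error $1/j$:
\begin{enumerate}
\item those of the first $j$ relations of the subalgebra which involve
only $a_1,\dots,a_j$, in a fixed enumeration of its relations;
\item $\|Q_j(a_i)\|\le\|a_i\|_1$ and
$\tr Q_j(a_i)=Tr_\omega(a_i)/\vol(M)$, for $i\le j$.
\end{enumerate}
These matrices define a unital $*$-homomorphism into
$\prod_jM_{N_j}(\complex)/\bigoplus_jM_{N_j}(\complex)$, which extends
by continuity to $C_c(M\rtimes\Gamma)$. Any unital linear lift of it is
the required matrix model.

The GNS construction for $Tr_\omega$ gives $L^\infty(M)\rtimes\Gamma$.
So this algebra is Connes embeddable, as in the proof of Theorem
\ref{thm:connes}. It contains the von Neumann algebra of $\Gamma$, so
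$\Gamma$ is hyperlinear. Finally, $\tr Q_j(g)\to0$ for $g\neq1$, so the
homomorphism $g\mapsto(Q_j(g))_j$ is injective and $\Gamma$ is MF.
$\Box$

\subsection{Two consequences}
A strict quantization involves a continuous field of $C^*$-algebras.
Under a hypothesis on the group alone, we obtain such a field for the
reduced groupoid algebra, with matrix algebras as the quantum fibers.

\begin{cor}
Let $M$ and $\Gamma$ be as in Theorem \ref{thm:group}. Suppose that
$C^*_r(\Gamma)$ is exact and is an MF algebra, that is, embeds in some
$\prod_jM_{N_j}(\complex)/\bigoplus_jM_{N_j}(\complex)$. Then
$C(M)\rtimes_r\Gamma$ is an MF algebra. Hence it is the fiber at $0$ of
a continuous field over $\{0\}\cup\{1/j:\ j\ge1\}$ whose other fibers
are matrix algebras.
\end{cor}
\pf Let $\mathcal B=\prod_jM_{N_j}(\complex)/\bigoplus_jM_{N_j}(\complex)$,
and let $Q:C_c(M\rtimes\Gamma)\to\mathcal B$ be given by Theorem
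\ref{thm:group}. It is faithful on $C(M)$, since the Liouville measure
has full support. By Fell's absorption principle,
$f\,g\mapsto Q(f\,g)\otimes\lambda_g$ embeds $C(M)\rtimes_r\Gamma$ in
$\mathcal B\otimes_{\min}C_r^*(\Gamma)$. By exactness, the latter embeds
in $\prod_jM_{N_j}(C^*_r(\Gamma))/\bigoplus_jM_{N_j}(C^*_r(\Gamma))$.
By \cite{bk}, a separable subalgebra of such a quotient of MF algebras
is MF, and every MF algebra is the fiber at $0$ of a field as stated.
$\Box$

\medskip
Theorem \ref{thm:group} shows at once that the non-hyperlinear groups
of \cite{alt} have no faithful symplectic $C^1$ action on an even
manifold. The next corollary is a more explicit restriction. Its
mechanism, a Kazhdan group conjugated into itself, is not ours; it comes
from the recent constructions of non-approximable groups.

\begin{cor}\label{cor:kazhdan}
Let $M$ be even, and let $\Lambda$ be a group of $C^1$
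symplectomorphisms which has property (T) as a discrete group. Let $h$
be a $C^1$ symplectomorphism with $h\Lambda h^{-1}\subset\Lambda$. Then
$\Lambda$ and $h\Lambda h^{-1}$ have the same invariant functions in
$L^\infty(M)$, and the same centralizer among $C^1$ symplectomorphisms.
\end{cor}
\pf Let $\Gamma$ be any countable group of $C^1$ symplectomorphisms
containing $\Lambda$ and $h$, and let $(Q_j)$ be its matrix model. Let
$\calh_j$ be $M_{N_j}(\complex)$ with the inner product defined by
$\tr$. The operators $\xi\mapsto Q_j(g)\,\xi\,Q_j(g)^*$ define a
homomorphism from the full group algebra $C^*(\Gamma)$ to
$\prod_jB(\calh_j)/\bigoplus_jB(\calh_j)$. Let $P\le P'$ be the images
of the Kazhdan projections of $\Lambda$ and $h\Lambda h^{-1}$. They are
unitarily equivalent and the target is a finite $C^*$-algebra, so
$P=P'$.

The target acts on an ultraproduct of the Hilbert spaces $\calh_j$.
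This space contains $L^2(L^\infty(M)\rtimes\Gamma)$, on which $\Gamma$
acts by conjugation. So $\Lambda$ and $h\Lambda h^{-1}$ have the same
commutant in $L^\infty(M)\rtimes\Gamma$. Both assertions follow, since
$\Gamma$ was arbitrary. $\Box$

\begin{rmk}
The same argument shows that Theorem \ref{thm:group} fails for measure
preserving homeomorphisms of a Cantor set. Let
$\Lambda=\integers^3\rtimes SL_3(\integers)$ act on $\reals^3$, let $h$
be multiplication by $2$, and let $\Gamma$ be the group they generate.
On $\{0,1\}^{\Gamma/\Lambda}$ with the uniform product measure, the
coordinate at the coset $h\Lambda$ is invariant under
$h\Lambda h^{-1}$ but not under $\Lambda$. So this transformation
groupoid has no matrix model.
\end{rmk}

\end{document}
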